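\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Localization to all orders in the density]{Localization to all orders in the density\\ for one-dimensional lattice gases in disorder}
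\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-dimensional quantum lattice gases with particle-conserving nearest-neighbor couplings in a random potential, such as the random XXZ and Hubbard chains. The disorder may be arbitrarily weak and the interaction arbitrarily strong. The main result is a logarithmic light cone at positive density $\rho$, which holds uniformly in the volume up to times exceeding every power of $1/\rho$. The proof rests on a few-body estimate obtained from a martingale and from analytic continuation in a single value of the potential. As applications, the Drude weights and the rate of entanglement growth at infinite temperature vanish to all orders in $\rho$, and the ferromagnetic XXZ chain in a positive field relaxes more slowly than any Arrhenius law.
\end{abstract}

\maketitle

\section{Introduction}

The central question of many-body localization is whether interacting particles in a random potential can remain an insulator at positive density \cite{BAA,GMP}; see \cite{Huv} for a recent account. Rigorous work on the dynamics at positive density has mostly treated the coupling between sites as a small parameter. Imbrie's diagonalization of strongly disordered spin chains \cite{Imb} assumes a bound on level spacings. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} show unconditionally that such chains have no normal heat conduction. Transport smaller than every power of the coupling was established for bosonic lattice systems in \cite{DH,BD}.

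A second line of work stays at zero density. Localization for a fixed number of particles goes back to \cite{AW09,CS}. For the XXZ chain, Beaud and Warzel \cite{BW} and Elgart, Klein and Stolz \cite{EKS} made the bounds uniform in the particle number within the droplet band. Elgart and Klein \cite{EK22,EK26} reached every fixed energy interval and proved a logarithmic light cone there. These results restrict the disorder and the interaction, increasingly so as the particle number or the energy grows. Moreover, as observed in \cite{BW}, a fixed energy interval typically contains no states of positive density.

This paper takes the density as the only small parameter. We show that in one dimension, for any strength of the disorder and of the interaction, the gas is localized to every finite order in the density. The bounds are uniform in the volume and hold in thermal states, in which both the particle number and the energy are extensive. We do not prove localization for infinite times at fixed density, which is not expected in this generality \cite{DHMS}.

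\subsection{Model and assumptions}

Each site of $\Z$ is in one of $q\geqslant2$ states $a\in\{0,\dots,q-1\}$. The state $a$ carries $\nu(a)$ particles, where $\nu(0)=0$ and $\nu(a)\in\N=\{1,2,\dots\}$ otherwise. A \emph{configuration} is a finitely supported map $\x:\Z\to\{0,\dots,q-1\}$, and its particle number is $|\x|:=\sum_j\nu(\x(j))$. Notation such as $u\in\x$, $\x\subset\Lambda$ or $\max\x$ always refers to the support. For finite $\Lambda\subset\Z$ we set
\[
 \X_\Lambda^n:=\{\x\subset\Lambda:|\x|=n\},\qquad
 \F_\Lambda:=\bigoplus_{n\geqslant0}\ell^2(\X_\Lambda^n)=\bigotimes_{j\in\Lambda}\mathbb C^q ,
\]
with orthonormal basis $\{\delta_\x\}$. The number operators are $N_j\delta_\x:=\nu(\x(j))\delta_\x$ and $N_I:=\sum_{j\in I}N_j$. For $\lambda>0$ the Hamiltonian is
\begin{equation}\label{eq:H}
 H_\Lambda:=\sum_{j\in\Lambda}\bigl(h_j+\lambda\,\omega(j)N_j\bigr)+\sum_{j,j+1\in\Lambda}h_{j,j+1}.
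\end{equation}
Here $h_j$ and $h_{j,j+1}$ are the translates of two fixed self-adjoint operators, on one and on two sites, which conserve the particle number. With $p_j$ the projection onto the kernel of $N_j$, we require
\[
 h_jp_j=0,\qquad p_jh_{j,j+1}p_j=p_{j+1}h_{j,j+1}p_{j+1}=0 .
\]
This is a normalization, achieved by dropping constants and moving one-site terms into $h_j$. It ensures that for $\Lambda'\subset\Lambda$ the compression of $H_\Lambda$ to configurations in $\Lambda'$ is $H_{\Lambda'}$. The disorder satisfies the hypotheses of \cite{BW}, which are in force throughout.
\begin{itemize}
 \item[\textbf{A1}] The random variables $\omega(j)$ are independent and identically distributed.
 \item[\textbf{A2}] Their law has a bounded density $\varrho$ which vanishes outside $[0,\omega_{\max}]$.
\end{itemize}
Unless stated otherwise, $\Lambda$ is a finite interval. All constants may depend on the model, that is, on $q$, $\nu$, $h_j$, $h_{j,j+1}$, $\lambda$ and $\varrho$.

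\begin{remark}
For hard-core particles, $q=2$ and $\nu(1)=1$, with annihilation operators $a_j$, the choice
\begin{equation}\label{eq:XXZ}
 h_j=2gN_j,\qquad h_{j,j+1}=-a_j^*a_{j+1}-a_{j+1}^*a_j-2gN_jN_{j+1}
\end{equation}
gives the Hamiltonian of \cite{BW}. Here any $g\in\R$ is allowed. Further examples are XXZ chains of higher spin and, after a Jordan--Wigner transformation, the Hubbard chain with a spin-independent potential ($q=4$).
\end{remark}

A \emph{state} is a density matrix $\Gamma$ on $\F_\Lambda$ which depends measurably on $\omega$. We write
\[
 \langle O\rangle:=\Tr\Gamma O,\qquad \|O\|_\Gamma:=\E\bigl[\langle O^*O\rangle\bigr]^{1/2}.
\]
The state is \emph{stationary} if it commutes with $H_\Lambda$, and \emph{$\rho$-dilute} if almost surely
\begin{equation}\label{eq:dilute}
 \bigl\langle\one(N_I\geqslant k)\bigr\rangle\leqslant(\rho|I|)^k\qquad\text{for all intervals $I\subset\Lambda$ and all $k\in\N$.}
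\end{equation}
The main examples are the Gibbs states $\Gamma_{\beta,z}\propto z^{N_\Lambda}e^{-\beta H_\Lambda}$ at small fugacity $z$.

\begin{lemma}\label{lem:gibbs}
For every $\beta\geqslant0$ there is $C_\beta<\infty$ such that $\Gamma_{\beta,z}$ is $C_\beta z$-dilute for all $z\in(0,1]$ and all $\Lambda$.
\end{lemma}
The short proof is deferred to Appendix~\ref{app:dilute}.

\subsection{Main results}

Given $u\in\Lambda$ and $\ell\in\N$, let $I_\ell:=\Lambda\cap[u-\ell,u+\ell]$. We compare the time evolution of an observable with its evolution inside this window,
\[
 O(t):=e^{itH_\Lambda}Oe^{-itH_\Lambda},\qquad O_\ell(t):=e^{itH_{I_\ell}}Oe^{-itH_{I_\ell}}.
\]

\begin{theorem}\label{thm:cone}
For every $k\in\N$ there are $C,c\in(0,\infty)$ with the following property. Let $\rho>0$, let $\Gamma$ be a $\rho$-dilute stationary state on any $\Lambda$, and let $u\in\Lambda$. Then every, possibly random, observable $O$ supported in $I_1$ with $\|O\|\leqslant1$ satisfies
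\begin{equation}\label{eq:cone}
 \|O(t)-O_\ell(t)\|_\Gamma\leqslant C\,(1+t^2)\bigl(e^{-c\ell}+(\rho\ell)^k\bigr)\qquad(\ell\in\N,\ t\in\R).
\end{equation}
\end{theorem}

To measure transport across a bond $\{u,u+1\}\subset\Lambda$, let $Z$ stand for either $N$ or $H$ and put
\[
 \Delta_u(t):=Z_{\Lambda\cap(-\infty,u]}(t)-Z_{\Lambda\cap(-\infty,u]} .
\]
This is the particle number, or the energy, carried across the bond in time $t$. We denote by $S_u(\psi)$ the entanglement entropy of a unit vector $\psi$ across the same bond.

\begin{theorem}\label{thm:transport}
For every $k\in\N$ there are $C,\rho_0\in(0,\infty)$ such that the following holds for all $\rho\leqslant\rho_0$, all $\Lambda$, all bonds $\{u,u+1\}\subset\Lambda$ and all $t\in\R$.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item In every $\rho$-dilute stationary state,
 \[ \|\Delta_u(t)\|_\Gamma\leqslant C\rho^{1/2}\bigl(1+\rho^k|t|\bigr). \]
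 \item If $\Gamma=\Gamma_{0,z}$ and $\rho=C_0z$, then for all real coefficients $\alpha_v$ indexed by the bonds,
 \[ \Bigl\|\sum_v\alpha_v\Delta_v(t)\Bigr\|_\Gamma^2\leqslant C\rho\,|\log\rho|\,\bigl(1+\rho^k|t|\bigr)^2\sum_v\alpha_v^2 . \]
 \item For the same state,
 \[ \sum_\x\langle\delta_\x,\Gamma\delta_\x\rangle\;\E\bigl[S_u(e^{-itH_\Lambda}\delta_\x)\bigr]\leqslant C\rho^{1/5}\bigl(1+\rho^k|t|\bigr). \]
\end{enumerate}
\end{theorem}

Both theorems are derived from a few-body estimate. For $\x,\y\in\X_\Lambda^n$ let $\dH(\x,\y)$ be the Hausdorff distance of the supports. On $\ell^2(\X_\Lambda^n)$ define the Green function and the eigenfunction correlator,
\[
 G_\Lambda(\x,\y;E):=\langle\delta_\x,(H_\Lambda-E)^{-1}\delta_\y\rangle,\qquad
 Q_\Lambda(\x,\y):=\sum_{E\in\sigma(H_\Lambda)}|\langle\delta_\x,P_E\delta_\y\rangle|\leqslant1,
\]
where $P_E$ are the eigenprojections.

\begin{theorem}\label{thm:few}
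For every $n\in\N$ there are $C,\mu\in(0,\infty)$ such that for all $\Lambda$, $E\in\R$ and $\x,\y\in\X_\Lambda^n$:
\begin{align}
 \E\bigl[|G_\Lambda(\x,\y;E)|^{1/2}\bigr]&\leqslant Ce^{-\mu\dH(\x,\y)},\label{eq:FM}\\
 \E\bigl[Q_\Lambda(\x,\y)\bigr]&\leqslant Ce^{-\mu\dH(\x,\y)}.\label{eq:EC}
\end{align}
\end{theorem}

Aizenman and Warzel \cite{AW09} obtained bounds of this form for large disorder or weak interaction, with thresholds depending on $n$. Reaching all orders in $\rho$ requires all $n$ in one and the same model, so we give a complete proof. Section~\ref{sec:wide} reduces it, by induction on $n$, to configurations of bounded diameter. These are treated in Section~\ref{sec:green}, where the usual smallness assumption is replaced by a non-perturbative argument. Section~\ref{sec:density} contains the passage to positive density.

Some comments are in order.
\begin{enumerate}[leftmargin=*]
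 \item Since $k$ is arbitrary, \eqref{eq:cone} confines $O(t)$ to a region of size of order $\log(2+|t|)$ as long as $|t|$ is at most a fixed power of $1/\rho$. On these time scales, a window of size of order $|\log\rho|$ makes the error smaller than any prescribed power of $\rho$. By comparison, particles of a clean gas meet after a time of order $1/\rho$.
 \item The Green--Kubo conductivity of $\Gamma_{0,z}$ at time $t$ is, up to normalization,
 \[ \varsigma(t):=\limsup_{\Lambda\nearrow\Z}\frac1{2t|\Lambda|}\Bigl\|\sum_v\Delta_v(t)\Bigr\|_\Gamma^2 . \]
 By (ii), $\varsigma(\rho^{-k})=O(\rho^k)$, and the Drude weight $\limsup_{t\to\infty}\varsigma(t)/t$ is $O(\rho^k)$ for every $k$. This holds for particles and for energy. By (iii), the asymptotic rate of entanglement growth from a random configuration is $O(\rho^k)$ as well.
 \item The relation between Fock-space localization and local integrals of motion was raised as a question in \cite{BW}. The proof of Theorem~\ref{thm:transport} gives an asymptotic answer. It produces operators $F_u$ of range $O(|\log\rho|)$ with $\|F_u\|_\Gamma\leqslant C\rho^{1/2}$ such that the dressed densities $N_u+F_u-F_{u-1}$ commute with $H_\Lambda$ up to $O(\rho^k)$ in $\|\cdot\|_\Gamma$.
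 \item We do not estimate how the constants grow with $k$, and we obtain no bound on $\varsigma(t)$ as $t\to\infty$ at fixed $\rho$. At weak disorder, rare dense bubbles are believed to restore conduction eventually \cite{DHMS}. The theorems show that in one dimension no such mechanism acts at a finite order in $\rho$.
\end{enumerate}

\subsection{The XXZ spin chain at low temperature}

The model \eqref{eq:XXZ} is unitarily equivalent to the spin-$\frac12$ XXZ chain with anisotropy $g$ in a random field, see \cite[Sec.~1.3]{BW}. In the ferromagnetic range $g\geqslant1$, Lemma~\ref{lem:gibbs} holds uniformly in the temperature.

\begin{proposition}\label{prop:ferro}
For the model \eqref{eq:XXZ} with $g\geqslant1$, the state $\Gamma_{\beta,z}$ is $z$-dilute for all $\beta\geqslant0$, $z\in(0,1]$ and $\Lambda$.
\end{proposition}
This is also proved in Appendix~\ref{app:dilute}. It turns low density into low temperature.

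\begin{corollary}\label{cor:arr}
Consider \eqref{eq:XXZ} with $g\geqslant1$ and $\lambda>0$. Let $b>0$ and let $\Gamma$ be the Gibbs state of $H_\Lambda+bN_\Lambda$ at inverse temperature $\beta$. For every $a>0$ there are $C,\beta_0<\infty$ such that for all $\beta\geqslant\beta_0$, all $\Lambda$ and $u$, all $O$ as in Theorem~\ref{thm:cone} and all $|t|\leqslant e^{a\beta}$:
\[
 \|\Delta_u(t)\|_\Gamma\leqslant Ce^{-\beta b/2},\qquad
 \|O(t)-O_{\lceil C\beta\rceil}(t)\|_\Gamma\leqslant e^{-a\beta}.
\]
\end{corollary}
\begin{proof}
Apply Theorems~\ref{thm:cone} and \ref{thm:transport}(i) with $\rho=z=e^{-\beta b}$ and $k>3a/b$.
\end{proof}

The time needed to carry particles or heat through the chain thus exceeds $e^{a\beta}$ for every activation energy $a$. This rules out, for this chain, the activated relaxation that mobile bubbles of a fixed size would produce, cf.~\cite[Sec.~3.5]{GP}.

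\section{Controlling wide configurations}\label{sec:wide}

In this section and the next we fix $n\in\N$ and assume Theorem~\ref{thm:few} for all smaller particle numbers. For $n=1$ nothing is assumed. Constants may depend on $n$, but not on $\Lambda$, $E$ or the configurations. We suppress $E$ and abbreviate
\[
 \tau_\Lambda(\x,\y):=\E\bigl[|G_\Lambda(\x,\y)|^{1/2}\bigr]=\tau_\Lambda(\y,\x),\qquad D(\x):=\max\x-\min\x .
\]
Adding a constant to the potential shifts the whole $n$-particle spectrum. By Fubini's theorem, a fixed $E$ is therefore almost surely not an eigenvalue, for any finite set $\Lambda$.

The matrix elements $H(\x,\y):=\langle\delta_\x,H_\Lambda\delta_\y\rangle$ do not depend on $\Lambda$. They are bounded by $C$, and each row has at most $C$ non-zero entries. If $H(\x,\y)\neq0$, then $\x$ and $\y$ agree outside one bond and have equally many particles on it, so $\dH(\x,\y)\leqslant1$. For $\x\subset\Lambda'\subset\Lambda$ the resolvent identity reads
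\begin{equation}\label{eq:res}
 G_\Lambda(\x,\y)=G_{\Lambda'}(\x,\y)\,\one(\y\subset\Lambda')-\sum_{\bu\subset\Lambda',\ \bv\not\subset\Lambda'}G_{\Lambda'}(\x,\bu)H(\bu,\bv)G_\Lambda(\bv,\y).
\end{equation}
The a priori bound on fractional moments and the summability estimates used below are collected in Appendix~\ref{app:aux}.

The aim of this section is the following fixed-energy version of the inductive step of \cite{AW09}.

\begin{proposition}\label{prop:wide}
There are $C,\mu\in(0,\infty)$ such that for all $\Lambda$, $E$ and $\x,\y\in\X_\Lambda^n$:
\begin{equation}\label{eq:wide}
 \tau_\Lambda(\x,\y)\leqslant C\bigl(e^{-\mu\dH(\x,\y)}+e^{-\mu\max\{D(\x),D(\y)\}}\bigr).
\end{equation}
In particular, for every site $m$,
\begin{equation}\label{eq:row}
 \sum_{\y\ni m}\tau_\Lambda(\x,\y)\leqslant C .
\end{equation}
\end{proposition}

The induction hypothesis enters through the deletion of an empty site. For $m\in\Lambda$ write $\Lambda^-:=\Lambda\cap(-\infty,m)$ and $\Lambda^+:=\Lambda\cap(m,\infty)$. Then $H_{\Lambda\setminus\{m\}}=H_{\Lambda^-}\otimes1+1\otimes H_{\Lambda^+}$, and the two summands are independent.

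\begin{lemma}\label{lem:split}
If $\x,\y\in\X^n_{\Lambda\setminus\{m\}}$ and $\x$ has particles on both sides of $m$, then $\tau_{\Lambda\setminus\{m\}}(\x,\y)\leqslant Ce^{-\mu\dH(\x,\y)}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:wide}]
By symmetry let $D:=D(\x)\geqslant D(\y)$. If $D<4n$, which includes the case $n=1$, then \eqref{eq:wide} follows from Lemma~\ref{lem:avg}(i). Otherwise two consecutive occupied sites of $\x$ are at least $D/n$ apart. Choose $m$ between them with $\dist(m,\x)\geqslant D/(4n)$, and use \eqref{eq:res} with $\Lambda'=\Lambda\setminus\{m\}$. Each contributing $\bu$ contains a neighbor of $m$, so $\dH(\x,\bu)\geqslant D/(4n)-1$. The Cauchy--Schwarz inequality, Lemma~\ref{lem:avg}(i), Lemma~\ref{lem:split} and Lemma~\ref{lem:sum} give
\[
 \E\bigl[|G_\Lambda(\x,\y)|^{1/4}\bigr]\leqslant Ce^{-\mu\dH(\x,\y)/2}+C\sum_{\bu}e^{-\mu\dH(\x,\bu)/2}
 \leqslant C\bigl(e^{-\mu\dH(\x,\y)/2}+e^{-\mu D/(16n)}\bigr).
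\]
Now $\tau_\Lambda(\x,\y)^2\leqslant\E[|G_\Lambda(\x,\y)|^{1/4}]\,\E[|G_\Lambda(\x,\y)|^{3/4}]$, and the last factor is bounded. This proves \eqref{eq:wide} with a smaller $\mu$. Lemma~\ref{lem:sum} then yields \eqref{eq:row}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $\x^\pm,\y^\pm$ be the restrictions to $\Lambda^\pm$. The Green function vanishes unless $|\x^\pm|=|\y^\pm|$, and both numbers lie between $1$ and $n-1$. With $P_e$ the eigenprojections of $H_{\Lambda^-}$,
\[
 G_{\Lambda\setminus\{m\}}(\x,\y;E)=\sum_e\langle\delta_{\x^-},P_e\delta_{\y^-}\rangle\,G_{\Lambda^+}(\x^+,\y^+;E-e).
\]
Write the non-zero vectors among the $P_e\delta_{\x^-}$ as $c_e\varphi_e$, with $c_e>0$ and $\varphi_e$ orthonormal. We average over the potential in $\Lambda^+$ first. By \eqref{eq:FM} for $|\x^+|$ particles,
\[
 \tau_{\Lambda\setminus\{m\}}(\x,\y)\leqslant Ce^{-\mu\dH(\x^+,\y^+)}\;\E\Bigl[\sum_ec_e^{1/2}\Bigr].
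\]
Since $\sum_e|\varphi_e(\w)|^3\leqslant1$, the Cauchy--Schwarz inequality gives
\[
 \sum_ec_e^{1/2}=\sum_\w\sum_e\bigl(c_e|\varphi_e(\w)|\bigr)^{1/2}|\varphi_e(\w)|^{3/2}\leqslant\sum_\w Q_{\Lambda^-}(\x^-,\w)^{1/2}.
\]
The expectation of the right side is bounded, by \eqref{eq:EC} for $|\x^-|$ particles and Lemma~\ref{lem:sum}. The same argument applies with the two sides exchanged, and $\dH(\x,\y)\leqslant\max_\pm\dH(\x^\pm,\y^\pm)$.
\end{proof}

\section{Bound on the few-body Green function}\label{sec:green}

Let $E_n\geqslant1$ be at least twice the norm of $H_\Lambda$ on $\ell^2(\X_\Lambda^n)$, for all $\Lambda$ and $\omega$. For $|E|>E_n$ the Neumann series gives $|G_\Lambda(\x,\y)|\leqslant2\cdot2^{-\dH(\x,\y)}$. We therefore assume $|E|\leqslant E_n$.

Let $I$ be an interval with $\max I=m-1$. For $\x\subset I$, and $\y\subset I\cup\{m\}$ containing $m$, we introduce the amplitude for leaving $I$ to the right,
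\[
 \widehat G_I(\x,\y):=\sum_{\bu\subset I}G_I(\x,\bu)H(\bu,\y),\qquad\widehat\tau_I(\x,\y):=\E\bigl[|\widehat G_I(\x,\y)|^{1/2}\bigr].
\]
The sum has at most $C$ non-zero terms, all with $\dH(\bu,\y)\leqslant1$. Hence $\E[|\widehat G_I(\x,\y)|^{3/4}]\leqslant C$, and $\widehat\tau_I$ obeys \eqref{eq:wide} and \eqref{eq:row} as well. The transmission through an interval of length $L$ is measured by
\[
 \Theta(L):=\sum_{\substack{\x\ni1,\ \y\ni L+1\\ \dH(\x,\y)\geqslant L/4}}\widehat\tau_{[1,L]}(\x,\y).
\]
By a finite-volume criterion in the spirit of \cite{ASFH,AW09}, it will be enough to make $\Theta$ small on one scale.

\begin{proposition}\label{prop:scale}
For all $\varepsilon>0$ and $L_0\in\N$ there is $L_1\in\N$ such that, for each $|E|\leqslant E_n$, some $L\in[L_0,L_1]$ satisfies $\Theta(L)\leqslant\varepsilon$.
\end{proposition}

The idea is as follows. If the potential is revealed from left to right, most sites $m$ hardly change the conditional expectation of $e^{iG_\Lambda(\x,\x)}$. This expectation is a bounded analytic function of $\omega(m)$ in a half-plane. It is then almost constant on large parts of the half-plane too, and hence close to its value for an infinite wall at $m$. That value has modulus one. So even an absorbing potential at $m$ absorbs almost nothing, which means that the wave does not get there. High walls are a classical device in one dimension \cite{SS}, and the use of boundary uniqueness is reminiscent of Kotani's theory \cite{Kot}, where the analytic variable is the energy.

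\begin{lemma}\label{lem:mart}
For $\Lambda=[1,L]$ and $\x\in\X_\Lambda^n$ let
\[
 M_m:=\E\bigl[e^{iG_\Lambda(\x,\x)}\,\big|\,\omega(1),\dots,\omega(m)\bigr],\qquad d_m(\x):=\E\bigl[|M_m-M_{m-1}|^2\bigr]^{1/2}.
\]
For every $\varepsilon>0$ there is $d>0$, independent of $L$, $\x$, $m$ and $|E|\leqslant E_n$, such that $\max\x<m\leqslant L$ and $d_m(\x)\leqslant d$ imply $\widehat\tau_{[1,m-1]}(\x,\y)\leqslant\varepsilon$ for all $\y$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Let $R\in\N$ and call a configuration narrow if its diameter is at most $R$. By \eqref{eq:wide} and Lemma~\ref{lem:sum}, the terms of $\Theta(L)$ in which $\x$ or $\y$ is not narrow add up to at most $CL^{2n}e^{-\mu L/4}+Ce^{-\mu R/2}$. Fix $R$ so that the second summand is at most $\varepsilon/3$. There are at most $A:=q^{R+1}$ narrow choices for each of $\x$ and $\y$. Let $d$ be given by Lemma~\ref{lem:mart} for $\varepsilon/(3A^2)$. Choose an integer $L_*\geqslant\max\{L_0,R+1,A/d^2\}$ such that the first summand is at most $\varepsilon/3$ for all $L\geqslant L_*$.

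Take $\Lambda=[1,2L_*]$. Martingale increments are orthogonal and $|M_m|\leqslant1$, so $\sum_md_m(\x)^2\leqslant1$ for each $\x$. Hence there is $m\in[L_*+1,2L_*]$ such that $d_m(\x)^2\leqslant A/L_*\leqslant d^2$ for all narrow $\x\ni1$. Then $\Theta(m-1)\leqslant\varepsilon$, and we may take $L_1=2L_*$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mart}]
\emph{Step 1: dependence on $t=\lambda\omega(m)$.} Let $P$ project onto the configurations containing $m$, so that $N_m\geqslant1$ on its range. Put $Y:=PH_\Lambda(1-P)$, $G^0:=(H_{\Lambda\setminus\{m\}}-E)^{-1}$ and
\[
 \xi:=YG^0\delta_\x,\qquad\Sigma:=P(H_\Lambda-tN_m-E)P-YG^0Y^* .
\]
The operator $\Sigma$ is self-adjoint on the range of $P$ and does not depend on $t$. By the Schur complement formula,
\[
 G_\Lambda(\x,\x)=f(t):=f_\infty+\langle\xi,(\Sigma+tN_m)^{-1}\xi\rangle,\qquad f_\infty:=G_{[1,m-1]}(\x,\x)\in\R .
\]
The vector $G^0\delta_\x$ lives on configurations in $[1,m-1]$. Thus $|\xi(\y)|=|\widehat G_{[1,m-1]}(\x,\y)|$ if $\max\y=m$, and $\xi(\y)=0$ otherwise. In particular, $f_\infty$ and $\xi$ depend only on $\omega(1),\dots,\omega(m-1)$. We claim that, for all $\y\ni m$,
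\begin{equation}\label{eq:tight}
 \E\bigl[\|\xi\|^{1/2}\bigr]\leqslant C,\qquad\E\bigl[\|(\Sigma+iN_m)\delta_\y\|^{1/2}\bigr]\leqslant C .
\end{equation}
The first bound follows from $\|\xi\|^{1/2}\leqslant\sum_\y|\xi(\y)|^{1/2}$ and \eqref{eq:row} for $\widehat\tau$. In the second, only $YG^0Y^*\delta_\y$ is not deterministically bounded. The vector $Y^*\delta_\y$ is a bounded combination of at most $C$ basis vectors $\delta_\bu$, and
\[
 \E\bigl[\|YG^0\delta_\bu\|^{1/2}\bigr]\leqslant C\sum_{\bv\ni m-1\text{ or }\bv\ni m+1}\tau_{\Lambda\setminus\{m\}}(\bu,\bv).
\]
If $\bu$ lies on one side of $m$, this is bounded by \eqref{eq:row} for $\Lambda^-$ or $\Lambda^+$. Otherwise it is bounded by Lemmas~\ref{lem:split} and \ref{lem:sum}. This proves \eqref{eq:tight}.

The function $f$ is rational, and analytic for $\im t<0$. There, with $\varphi(t):=(\Sigma+tN_m)^{-1}\xi$, we have $\im\langle\xi,\varphi(t)\rangle=|\im t|\,\langle\varphi(t),N_m\varphi(t)\rangle$. Consequently $\|\varphi(t)\|\leqslant\|\xi\|/|\im t|$ and
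\begin{equation}\label{eq:herg}
 \im f(t)\geqslant|\im t|\,\|\varphi(t)\|^2,\qquad|f(t)-f_\infty|\leqslant\|\xi\|^2/|\im t| .
\end{equation}

\emph{Step 2: analytic continuation.} Fix $\omega(1),\dots,\omega(m-1)$ and let $\Phi(t)$ be the average of $e^{if(t)}$ over the $\omega(j)$ with $j>m$. By \eqref{eq:herg}, $\Phi$ is analytic and bounded by $1$ in the lower half-plane. By Fubini's theorem and dominated convergence, its boundary values are given by the same average at almost every real $t$. Moreover $M_m=\Phi(\lambda\omega(m))$. Let $s^2\leqslant1$ be the mean of $|M_m-M_{m-1}|^2$ over $\omega(m)$, so that $\E[s^2]=d_m(\x)^2$.

By Chebyshev's inequality and \textbf{A2}, the set of $t\in[0,\lambda\omega_{\max}]$ with $|\Phi(t)-M_{m-1}|\leqslant2s$ has Lebesgue measure at least $3\lambda/(4\|\varrho\|_\infty)$. Its harmonic measure seen from $-i\eta$, $\eta\geqslant1$, is then at least $c/\eta$, where $c\in(0,1]$ depends only on the model. Elsewhere on the real line $|\Phi-M_{m-1}|\leqslant2$. The logarithm of the modulus of a bounded analytic function is at most the Poisson integral of its boundary values. Hence
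\[
 |\Phi(-i\eta)-M_{m-1}|\leqslant2s^{c/\eta}\qquad(\eta\geqslant1),
\]
and so $|\Phi(-i)-\Phi(-i\eta)|\leqslant4s^{c/\eta}$. By \eqref{eq:herg} we also have $|\Phi(-i\eta)-e^{if_\infty}|\leqslant\|\xi\|^2/\eta$. Since $|e^{if_\infty}|=1$, it follows that
\[
 1-|\Phi(-i)|\leqslant\min\{1,\|\xi\|^2/\eta\}+4s^{c/\eta}\leqslant\eta^{-1/4}\|\xi\|^{1/2}+4s^{c/\eta}.
\]
On the other hand, \eqref{eq:herg} bounds $|\Phi(-i)|$ by the conditional expectation of $e^{-\|\varphi\|^2}$, where $\varphi:=\varphi(-i)$. We take expectations and use \eqref{eq:tight} and Jensen's inequality:
\begin{equation}\label{eq:absorb}
 \E\bigl[1-e^{-\|\varphi\|^2}\bigr]\leqslant C\eta^{-1/4}+4\,d_m(\x)^{c/\eta}\qquad(\eta\geqslant1).
\end{equation}

\emph{Step 3: conclusion.} Since $\xi=(\Sigma-iN_m)\varphi$, we have $|\xi(\y)|\leqslant\|(\Sigma+iN_m)\delta_\y\|\,\|\varphi\|$. For $\theta>0$, \eqref{eq:tight} and H\"older's inequality give
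\[
 \widehat\tau_{[1,m-1]}(\x,\y)=\E\bigl[|\xi(\y)|^{1/2}\bigr]\leqslant C\theta^{1/2}+\E\bigl[|\xi(\y)|^{3/4}\bigr]^{2/3}\,\mathbb P(\|\varphi\|>\theta)^{1/3}.
\]
The moment of order $3/4$ is bounded, and the probability is at most $(1-e^{-\theta^2})^{-1}$ times \eqref{eq:absorb}. It remains to choose first $\theta$ small, then $\eta$ large, and then $d$ small.
\end{proof}

The finite-volume criterion rests on the following factorization.

\begin{lemma}\label{lem:cut}
Let $m\in\Lambda$, $\x\in\X^n_{\Lambda^-}$ and $\y\in\X^n_{\Lambda^+}$. Then
\begin{equation}\label{eq:cut}
 \tau_\Lambda(\x,\y)\leqslant C\sum_{\bu\ni m}\widehat\tau_{\Lambda^-}(\x,\bu)\sum_{\bv\ni m+1}\tau_{\Lambda^+}(\bv,\y).
\end{equation}
The same holds with $\widehat\tau_\Lambda$, $\widehat\tau_{\Lambda^+}$ in place of $\tau_\Lambda$, $\tau_{\Lambda^+}$, provided $\Lambda^+\neq\emptyset$ and $\min\y>m$.
\end{lemma}
\begin{proof}
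We apply \eqref{eq:res} with $\Lambda'=\Lambda^-$, and then its adjoint with $\Lambda'=\Lambda^+$:
\[
 G_\Lambda(\x,\y)=\sum_{\bu,\w\ni m}\ \sum_{\bv\ni m+1}\widehat G_{\Lambda^-}(\x,\bu)\,G_\Lambda(\bu,\w)\,H(\w,\bv)\,G_{\Lambda^+}(\bv,\y).
\]
Only $G_\Lambda(\bu,\w)$ depends on $\omega(m)$, and Lemma~\ref{lem:avg}(i) with $u=v=m$ removes it. The two outer factors are independent, which gives \eqref{eq:cut}. For the second claim, note that the configurations $\y'\subset\Lambda$ with $H(\y',\y)\neq0$ lie in $\Lambda^+$. Multiply the identity for $G_\Lambda(\x,\y')$ by $H(\y',\y)$, sum over $\y'$ and argue as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
\emph{1.~Decay of $\Theta$.} Let $L\geqslant4$, and let $\mu$ be as in \eqref{eq:wide}. The terms of $\Theta(2L+1)$ with $\max\{D(\x),D(\y)\}>3L/4$ add up to at most $CL^{2n}e^{-\mu L/2}$. To the other terms we apply Lemma~\ref{lem:cut} with $m=L+1$. The resulting pairs satisfy $\dH(\x,\bu)\geqslant L/4$ and $\dH(\bv,\y)\geqslant L/4$. By translation invariance, with $\mu':=\mu/6$,
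\[
 \Theta(2L+1)\leqslant C_*\bigl(\Theta(L)^2+e^{-2\mu'(L+1)}\bigr).
\]
Thus $\gamma(L):=(C_*+1)(\Theta(L)+e^{-\mu'(L+1)})$ satisfies $\gamma(2L+1)\leqslant\gamma(L)^2$. By Proposition~\ref{prop:scale} there is $L_1$, independent of $E$, such that $\gamma(L^{(0)})\leqslant e^{-1}$ for some $L^{(0)}\in[4,L_1]$. Along the sequence $L^{(j+1)}:=2L^{(j)}+1$ we obtain
\begin{equation}\label{eq:theta}
 \Theta(L^{(j)})\leqslant e^{-2^j}\leqslant e^{-L^{(j)}/(L_1+1)} .
\end{equation}

\emph{2.~Proof of \eqref{eq:FM}.} Let $r:=\dH(\x,\y)$. By \eqref{eq:wide} we may assume that $r\geqslant2L_1+6$ and $D(\x),D(\y)<r/4$. After exchanging $\x$ and $\y$ if necessary, we then have $\min\y-\max\x\geqslant r/2$. Let $L$ be the largest $L^{(j)}\leqslant r/2-3$, so that $L\geqslant r/4-2$. Put $m:=\max\x+1$, and note that $m+L+1<\min\y$. By \eqref{eq:cut} and \eqref{eq:row},
\[
 \tau_\Lambda(\x,\y)\leqslant C\sum_{\bv\ni m+1}\tau_{\Lambda^+}(\bv,\y).
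\]
All these $\bv$ have $\dH(\bv,\y)\geqslant L$. By \eqref{eq:wide} and Lemma~\ref{lem:sum}, those with $D(\bv)>3L/4$ contribute at most $Ce^{-3\mu L/8}$. For the others we use \eqref{eq:cut} in $\Lambda^+$ at the site $m+L+1$, followed by \eqref{eq:row}. They contribute at most $C\Theta(L)$. Now \eqref{eq:theta} gives \eqref{eq:FM}.

\emph{3.~Proof of \eqref{eq:EC}.} We resample one site, as in \cite{A94,AW09}. Let $\mu$ now be the rate in \eqref{eq:FM}. Since $Q_\Lambda$ is symmetric, we may assume that some $u\in\x$ has $\dist(u,\y)=r:=\dH(\x,\y)$. Then $\dH(\y,\w)\geqslant r$ for all $\w\ni u$. Let $H'$ and $G'$ be obtained from $H_\Lambda$ and $G_\Lambda$ by replacing $\omega(u)$ with an independent copy $\omega'(u)$. Let $\mathcal E$ consist of the eigenvalues of $H'$ and of those $E\in[-E_n,E_n]$ for which
\[
 |G'(\y,\w;E)|>e^{-\mu\dH(\y,\w)}\quad\text{for some }\w\ni u .
\]
By Markov's inequality, \eqref{eq:FM} and Lemma~\ref{lem:sum}, $\E[|\mathcal E|]\leqslant Ce^{-\mu r/4}$. For an eigenvalue $E\notin\mathcal E$ of $H_\Lambda$ we have
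\[
 P_E\delta_\x=\lambda\bigl(\omega'(u)-\omega(u)\bigr)(H'-E)^{-1}N_uP_E\delta_\x .
\]
These eigenvalues therefore contribute at most $C\sum_{\w\ni u}e^{-\mu\dH(\y,\w)}Q_\Lambda(\w,\x)\leqslant Ce^{-\mu r/2}$ to $Q_\Lambda(\x,\y)$. By the Cauchy--Schwarz inequality, the others contribute at most $\langle\delta_\x,\one_{\mathcal E}(H_\Lambda)\delta_\x\rangle^{1/2}$. Since $\mathcal E$ is independent of $\omega(u)$, Lemma~\ref{lem:avg}(ii) bounds the expectation of this term by $C\,\E[|\mathcal E|]^{1/2}$. This proves \eqref{eq:EC} with a smaller $\mu$ and closes the induction.
\end{proof}

\section{From few particles to positive density}\label{sec:density}

We first convert \eqref{eq:EC} into a light cone for a window containing few particles. Empty stretches between the particles play a similar role in \cite{EK26}.

\begin{lemma}\label{lem:window}
For every $K\in\N$ there are $C,c\in(0,\infty)$ with the following property. For all $\Lambda$, $u$ and $\ell$ there is a random variable $\epsilon$ with $\E[\epsilon]\leqslant Ce^{-c\ell}$ such that
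\[
 \bigl\|[O_\ell(t),B]\,\one(N_{I_\ell}\leqslant K)\bigr\|\leqslant(1+|t|)\,\epsilon\,\|O\|\,\|B\|
\]
for all $t\in\R$, all $O$ supported in $I_1$, and all $B$ supported at one of the sites $u\pm\ell$ in $\Lambda$.
\end{lemma}
\begin{proof}
We work in $\F_I$ with $I=I_\ell$, and take $\|O\|=\|B\|=1$ and $B$ at $u+\ell$. The other side is treated in the same way. Let $r$ be the largest integer with $(K+1)(4r+3)\leqslant\ell-2$. If $r<1$, then $\ell$ is bounded and $\epsilon=2$ will do. Otherwise put $\bar\nu:=\max\nu$ and $K':=K+4\bar\nu$. Let $\epsilon_0$ be the sum of $Q_I(\bu,\bv)$ over all $\bu,\bv\in\X_I^n$ with $1\leqslant n\leqslant K'$ and $\dH(\bu,\bv)\geqslant r$. By \eqref{eq:EC}, $\E[\epsilon_0]\leqslant C\ell^{2K'}e^{-\mu r}$.

Fix $\x\subset I$ with $|\x|\leqslant K$. One of $K+1$ disjoint blocks of $4r+3$ sites in $[u+2,u+\ell-1]$ does not meet $\x$. Call its center $m$. For $j=0,1,2$, let $\mathcal D_j$ be the span of the configurations with at most $K'$ particles, none of them within distance $jr+1$ of $m$. By the definition of $\epsilon_0$,
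\begin{equation}\label{eq:leak}
 \dist\bigl(e^{-isH_I}\psi,\mathcal D_{j-1}\bigr)\leqslant\epsilon_0\|\psi\|\qquad(\psi\in\mathcal D_j,\ j=1,2,\ s\in\R).
\end{equation}
Let $H':=H_{I\setminus\{m\}}$, acting trivially on the site $m$. The difference $H_I-H'$ has norm at most $C$ and annihilates $\mathcal D_0$. Duhamel's formula and \eqref{eq:leak} give
\begin{equation}\label{eq:duh}
 \bigl\|(e^{-isH_I}-e^{-isH'})\psi\bigr\|\leqslant C|s|\epsilon_0\|\psi\|\qquad(\psi\in\mathcal D_1).
\end{equation}

Now let $\psi$ be $\delta_\x$ or $B\delta_\x$. It lies in $\mathcal D_2\subset\mathcal D_1$ and has at most $K+\bar\nu$ particles. Let $\psi_1$ be the projection of $e^{-itH_I}\psi$ onto $\mathcal D_1$. By \eqref{eq:leak} and \eqref{eq:duh}, it is within $C(1+|t|)\epsilon_0$ of both $e^{-itH_I}\psi$ and $e^{-itH'}\psi$. Since $O\psi_1\in\mathcal D_1$, another application of \eqref{eq:duh} yields
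\[
 \bigl\|O_\ell(t)\psi-e^{itH'}Oe^{-itH'}\psi\bigr\|\leqslant C(1+|t|)\epsilon_0 .
\]
The operator $e^{itH'}Oe^{-itH'}$ is supported to the left of $m$, so it commutes with $B$. Hence $\|[O_\ell(t),B]\delta_\x\|\leqslant C(1+|t|)\epsilon_0$. There are at most $C\ell^K$ choices of $\x$, so we may take $\epsilon=C\ell^K\epsilon_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Write $H_\Lambda=H_{I_\ell}+H_{\Lambda\setminus I_\ell}+H_\partial$. The boundary term $H_\partial$ is a sum of at most $2q^2$ products $B'B$ of bounded operators, where $B$ acts at $u\pm\ell$ and $B'$ acts outside $I_\ell$. We have $[B'B,O_\ell(s)]=B'X$ with $X:=[B,O_\ell(s)]$ and $\|X\|\leqslant C$. Split $X$ with the help of $\one(N_{I_\ell}\leqslant K)$, where $K=2k-1$. Lemma~\ref{lem:window} and \eqref{eq:dilute} give
\[
 \|X\|_\Gamma\leqslant C\bigl((1+|s|)\,\E[\epsilon]\bigr)^{1/2}+C\bigl(\rho(2\ell+1)\bigr)^k .
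\]
Therefore, with a smaller $c$,
\begin{equation}\label{eq:comm}
 \bigl\|[H_\partial,O_\ell(s)]\bigr\|_\Gamma\leqslant C(1+|s|)\bigl(e^{-c\ell}+(\rho\ell)^k\bigr).
\end{equation}
Duhamel's formula reads
\[
 O(t)-O_\ell(t)=i\int_0^te^{i(t-s)H_\Lambda}[H_\partial,O_\ell(s)]\,e^{-i(t-s)H_\Lambda}\,ds .
\]
As $\Gamma$ is stationary, conjugation with the full dynamics preserves $\|\cdot\|_\Gamma$, and \eqref{eq:cone} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Put $T:=\rho^{-k}$. We use \eqref{eq:cone} and \eqref{eq:comm} with $6k+5$ in place of $k$, and take $\ell:=\lceil(6k+4)c^{-1}|\log\rho|\rceil$. If $\rho_0$ is small, then $\rho(2\ell+1)\leqslant\frac12$ and
\begin{equation}\label{eq:fine}
 \|O(s)-O_\ell(s)\|_\Gamma+\bigl\|[H_\partial,O_\ell(s)]\bigr\|_\Gamma\leqslant C\rho^{4k+4}\qquad(|s|\leqslant T).
\end{equation}

(i) Let $I=I_\ell$ and $I^-:=I\cap(-\infty,u]$. The current
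\[
 J_u:=i\bigl[H_\Lambda,Z_{\Lambda\cap(-\infty,u]}\bigr]=i[H_I,Z_{I^-}]
\]
is supported in $I_1$ and has norm at most $C$. The amount transported by the window dynamics is
\[
 \Delta^\ell(s):=e^{isH_I}Z_{I^-}e^{-isH_I}-Z_{I^-}=\int_0^s(J_u)_\ell(s')\,ds' .
\]
We claim that $\|\Delta^\ell(s)\|_\Gamma\leqslant C\rho^{1/2}$ for all $s$. The operator commutes with $N_I$ and has norm at most $Cn$ where $N_I=n$. By \eqref{eq:dilute}, the sectors $n\geqslant2$ contribute at most $C\rho\ell\leqslant C\rho^{1/2}$.

For $n=1$, let $\x\in\X_I^1$ be located at $v$. If $v>u$, then $\|\Delta^\ell(s)\delta_\x\|\leqslant C\sum_{\y\subset I^-}Q_I(\x,\y)$. If $v\leqslant u$, conservation of $Z_I$ lets us replace $Z_{I^-}$ by $Z_{I^-}-Z_I$, which gives the same bound with the sum over $\y\subset I\cap[u,\infty)$. Since also $\|\Delta^\ell(s)\delta_\x\|\leqslant C$, we get $\E[\|\Delta^\ell(s)\delta_\x\|^2]\leqslant Ce^{-\mu|v-u|}$ from \eqref{eq:EC}. The projection onto the configuration $\x$ in $I$ has expectation at most $\rho$ in $\Gamma$. By the triangle inequality, the sector $n=1$ contributes at most $C\rho^{1/2}\sum_ve^{-\mu|v-u|/2}$. This proves the claim.

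As in \cite{DH}, we now write the current as a time derivative plus a small remainder. Define
\[
 F_u:=\frac1T\int_0^T\Delta^\ell(s)\,ds,\qquad R_u:=J_u+i[H_\Lambda,F_u]=\frac{\Delta^\ell(T)}T+i[H_\partial,F_u].
\]
The last identity holds because $i[H_I,\Delta^\ell(s)]=(J_u)_\ell(s)-J_u$. The claim and \eqref{eq:fine} give
\begin{equation}\label{eq:FR}
 \|F_u\|_\Gamma\leqslant C\rho^{1/2},\qquad\|R_u\|_\Gamma\leqslant C\rho^{1/2}T^{-1}+CT\rho^{4k+4}\leqslant C\rho^{k+1/2}.
\end{equation}
For all times,
\begin{equation}\label{eq:cobound}
 \Delta_u(t)=\int_0^tJ_u(s)\,ds=F_u-F_u(t)+\int_0^tR_u(s)\,ds ,
\end{equation}
and (i) follows by stationarity.

(ii) The state $\Gamma_{0,z}$ is a product state and commutes with every operator that conserves the particle number. Hence $\langle F_v\rangle=\langle R_v\rangle=0$ for every $\omega$. Both operators are supported within distance $\ell+1$ of $v$. Thus $\langle F_vF_{v'}\rangle=\langle R_vR_{v'}\rangle=0$ for $|v-v'|>2\ell+2$, and
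\[
 \Bigl\|\sum_v\alpha_vF_v\Bigr\|_\Gamma^2\leqslant(4\ell+5)\max_v\|F_v\|_\Gamma^2\sum_v\alpha_v^2 .
\]
The same holds for $R_v$. Now use \eqref{eq:FR} and \eqref{eq:cobound}.

(iii) We need two standard facts. The first is the Lieb--Robinson bound \cite{LR}, in the form \cite[Thm.~3.4]{NSY}: there is $v_0\geqslant1$, depending only on the model, such that
\begin{equation}\label{eq:LR}
 \|O(s)-O_{\ell'}(s)\|\leqslant C\|O\|\,e^{v_0|s|-\ell'}
\end{equation}
for all $O$ supported in $I_1$ and all $\ell'\in\N$. The second concerns unitaries $V,V'$ supported in $I_{\ell'}$ and a unit vector $\psi$:
\begin{equation}\label{eq:AF}
 |S_u(V\psi)-S_u(V'\psi)|\leqslant C\ell'\,\|(V-V')\psi\|^{1/2}.
\end{equation}
Indeed, the two vectors have the same reduced state to the left of $I_{\ell'}$. The left side is thus a difference of conditional entropies of $I_{\ell'}\cap(-\infty,u]$, a system of dimension $d\leqslant q^{\ell'+1}$. Such a difference is at most $2\log d$. For states at trace-norm distance $\varepsilon<1$, it is also at most $4\varepsilon\log d$ plus twice the binary entropy of $\varepsilon$ \cite{AF}. This gives \eqref{eq:AF}.

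Let $h:=h_{u,u+1}$ and $\ell_j:=2^j\ell$. For $|s|\leqslant T$ define
\[
 W_j(s):=e^{is(H_{I_{\ell_j}}-h)}e^{-isH_{I_{\ell_j}}},\qquad\text{so that}\qquad\frac{d}{ds}W_j(s)=-iW_j(s)\,h_{\ell_j}(s).
\]
Multiplying from either side by unitaries that conserve the particle number preserves both $\|\cdot\|$ and $\|\cdot\|_\Gamma$. Differentiating $W_{j+1}W_j^*$ therefore bounds $W_{j+1}(s)-W_j(s)$, in either norm, by the time integral of the norm of $h_{\ell_{j+1}}-h_{\ell_j}$. Estimate \eqref{eq:fine}, applied in the volume $I_{\ell_j}$, gives $\|h_{\ell_j}(s)-h_\ell(s)\|_\Gamma\leqslant C\rho^{4k+4}$ for all $j$. Together with \eqref{eq:LR}, this yields
\[
 \varepsilon_j:=\|W_{j+1}(s)-W_j(s)\|_\Gamma\leqslant CT\min\bigl\{\rho^{4k+4},e^{v_0T-\ell_j}\bigr\}.
\]
Splitting the sum at $\ell_j=2v_0T$, we find $\sum_j\ell_j\varepsilon_j^{1/2}\leqslant C\rho$. Moreover, $W_0(s)$ acts as the identity when $I_\ell$ is empty, so $\|W_0(s)-1\|_\Gamma\leqslant C(\rho\ell)^{1/2}$.

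Let $\psi(t):=e^{-itH_\Lambda}\delta_\x$, and let $\overline S(t)$ be the average of $S_u(\psi(t))$ over $\x$ and $\omega$ that appears in (iii). For large $j$ we have $I_{\ell_j}=\Lambda$. Then $\psi(t+s)$ and $W_j(s)\psi(t)$ differ by a unitary which factorizes across the bond, so they have the same entropy. By stationarity, the average of $\|X\psi(t)\|^2$ is $\|X\|_\Gamma^2$ for every operator $X$. Telescoping with \eqref{eq:AF} and using Jensen's inequality, we obtain
\[
 |\overline S(t+s)-\overline S(t)|\leqslant C\ell(\rho\ell)^{1/4}+C\sum_j\ell_j\varepsilon_j^{1/2}\leqslant C\rho^{1/5}\qquad(t\in\R,\ |s|\leqslant T).
\]
Since $\overline S(0)=0$, the claim follows after at most $1+|t|/T$ steps.
\end{proof}

\appendix

\section{Proof of diluteness}\label{app:dilute}

\begin{proof}[Proof of Lemma~\ref{lem:gibbs}]
For a chain with uniformly bounded nearest-neighbor interactions, Araki's estimate \cite{Ara,PP} bounds $\|e^{\beta H_\Lambda/2}Xe^{-\beta H_\Lambda/2}\|^2$ by $C\|X\|^2$ for all one-site operators $X$. The constant $C\geqslant1$ depends on $\beta$, but not on $\Lambda$ or $\omega$. For a configuration $\y$, let $A_\y$ be the product over $j\in\y$ of the matrix units that send the state $\y(j)$ to the empty state. Then
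\[
 \langle A_\y^*A_\y\rangle=\|A_\y\Gamma^{1/2}\|_{\mathrm{HS}}^2\leqslant\|\Gamma^{-1/2}A_\y\Gamma^{1/2}\|^2\leqslant\prod_{j\in\y}Cz^{\nu(\y(j))}.
\]
For $1\leqslant s\leqslant1/z$ it follows that
\[
 \langle s^{N_I}\rangle=\sum_{\y\subset I}\langle A_\y^*A_\y\rangle\prod_{j\in\y}\bigl(s^{\nu(\y(j))}-1\bigr)\leqslant(1+qCsz)^{|I|}.
\]
Take $s=(qCz|I|)^{-1}$. If $s\geqslant1$, Markov's inequality gives $\langle\one(N_I\geqslant k)\rangle\leqslant es^{-k}\leqslant(eqCz|I|)^k$. If $s<1$, this bound is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ferro}]
Let $T_j$ exchange the sites $j$ and $j+1$. As in \cite[App.~A]{BW}, we have $H_\Lambda=\sum_j(1-T_j)+U$ with the diagonal operator
\[
 U=(g-1)\sum_{j,j+1\in\Lambda}(N_j-N_{j+1})^2+g(N_{\min\Lambda}+N_{\max\Lambda})+\lambda\sum_{j\in\Lambda}\omega(j)N_j .
\]
We use the random stirring representation \cite{Tot}. Let transpositions occur on each bond at rate one during $[0,\beta]$, and let $\x_s$ be the resulting trajectory of $\x$. The Feynman--Kac formula writes $\langle\delta_\x,e^{-\beta H_\Lambda}\delta_\x\rangle$ as the mean of $\one(\x_\beta=\x)\exp(-\int_0^\beta U(\x_s)\,ds)$.

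Fix the transpositions. Then $\x_\beta=\x$ exactly if $\x$ is a union of cycles $\gamma$ of their product. With $\sigma_\gamma\in\{0,1\}$ indicating the occupied cycles, the weight in $\Gamma_{\beta,z}$ is proportional to
\[
 \exp\Bigl(-\sum_{\gamma,\gamma'}J_{\gamma\gamma'}\one(\sigma_\gamma\neq\sigma_{\gamma'})-\sum_\gamma b_\gamma\sigma_\gamma\Bigr)\prod_\gamma z^{|\gamma|\sigma_\gamma},\qquad J_{\gamma\gamma'},\,b_\gamma\geqslant0 .
\]
Let $\mathcal C$ be the set of cycles that meet a given set $\y$ of $k$ sites. Remove the factors $z^{|\gamma|\sigma_\gamma}$ with $\gamma\in\mathcal C$, and merge the spins in $\mathcal C$ into one. The result is an Ising ferromagnet in which all fields favor $0$. By Griffiths' first inequality \cite{Gri}, the merged spin is at least as likely to be $0$ as $1$. The removed factors are at most $z^k$ when $\mathcal C$ is occupied. Hence the weight of ``$\mathcal C$ occupied'' is at most $z^k$ times the weight of ``$\mathcal C$ empty''. Averaging over the transpositions gives $\langle\prod_{j\in\y}N_j\rangle\leqslant z^k$. Summing over $\y\subset I$ gives \eqref{eq:dilute}.
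\end{proof}

\section{Averaging and summability}\label{app:aux}

The first lemma is standard \cite{AM,AW09,AWbook}. We recall the proof because our class of models is larger.

\begin{lemma}\label{lem:avg}
Let $\Lambda$ be a finite set, $n\in\N$, $\x,\y\in\X_\Lambda^n$, $u\in\x$ and $v\in\y$.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item For $s\in(0,1)$ and $E\in\R$, the average of $|G_\Lambda(\x,\y;E)|^s$ over $\omega(u)$ and $\omega(v)$ is almost surely bounded by a constant depending only on $s$, $\lambda$ and $\varrho$.
 \item For every Borel set $\mathcal E\subset\R$, the average of $\langle\delta_\x,\one_{\mathcal E}(H_\Lambda)\delta_\x\rangle$ over $\omega(u)$ is at most $\lambda^{-1}\|\varrho\|_\infty|\mathcal E|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M:=N_{\{u,v\}}$ and let $P$ project onto its range, which contains $\delta_\x$ and $\delta_\y$. Put $t:=\lambda(\omega(u)+\omega(v))/2$, and fix $\omega(u)-\omega(v)$ and all other variables. By the Schur complement formula,
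\[
 P(H_\Lambda-\zeta)^{-1}P=M^{-1/2}\bigl(\Sigma(\zeta)+t\bigr)^{-1}M^{-1/2},
\]
where $\Sigma(\zeta)$ does not depend on $t$.

For real $\zeta=E$, the matrix $\Sigma(E)$ is almost surely well defined and self-adjoint. Thus $G_\Lambda(\x,\y;E)=\sum_jc_j/(t-t_j)$ with real $t_j$ and $\sum_j|c_j|\leqslant1$. By Boole's inequality, the set of $t$ on which this exceeds $R$ in modulus has measure at most $C/R$. Integration against the bounded, compactly supported densities proves (i).

For (ii) take $v=u$ and $\im\zeta>0$. Then $\im\Sigma(\zeta)<0$, and a contour integration gives $\int\im\langle\psi,(\Sigma(\zeta)+t)^{-1}\psi\rangle\,dt=\pi\|\psi\|^2$. Apply this to $\psi=M^{-1/2}\delta_\x$ and use Stone's formula.
\end{proof}

\begin{lemma}\label{lem:sum}
For $a>0$ and $n\in\N$ there is $C<\infty$ such that for all $n$-particle configurations $\x$, all $m\in\Z$ and all $r\geqslant0$,
\[
 \sum_{\y:\ \dH(\x,\y)\geqslant r}e^{-a\dH(\x,\y)}+\sum_{\y\ni m:\ D(\y)\geqslant r}e^{-aD(\y)}\leqslant Ce^{-ar/2},
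\]
where the sums run over $n$-particle configurations on $\Z$.
\end{lemma}
\begin{proof}
A set of $s$ sites supports at most $(qs)^n$ configurations with $n$ particles. The condition $\dH(\x,\y)\leqslant j$ confines $\y$ to at most $n(2j+1)$ sites. The conditions $\y\ni m$ and $D(\y)\leqslant j$ confine it to $2j+1$ sites. Both sums are therefore bounded by $C\sum_{j\geqslant r}(j+1)^ne^{-aj}$.
\end{proof}

\end{document}
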